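\documentclass[leqno]{article}
\usepackage{amssymb,amsmath,enumerate}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{rem}[lemma]{Remark}
\newcommand{\pf}{\noindent{\it Proof.~~}}
\newcommand{\qd}{\hfill$\Box$\smallskip}
\newcommand{\M}{{\mathcal M}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\R}{{\mathcal R}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\ez}{{\mathbb E}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\nz}{{\mathbb N}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ten}{\otimes}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}

\begin{document}

\title{Primary and non-primary noncommutative $L_p$-spaces}
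\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $1<p<\infty$, $p\ne2$. We prove that the Banach space $L_p(\N)$ is not
primary if $\N$ is a $\si$-finite factor of type III$_\la$, $0<\la<1$, or the
hyperfinite factor of type III$_1$. The algebra of operators on such a space
has at least $2^{2^{\aleph_0}}$ maximal ideals. The reason is that complemented
isomorphic embeddings preserve the modular spectrum, up to sign and a bounded
error. We derive this from Rosenthal type estimates for rectangular arrays. In
contrast, the $L_p$-space of the hyperfinite II$_1$ factor is primary.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction and preliminaries}

A Banach space $X$ is \emph{primary} if, whenever $X=Y\oplus Z$, one of $Y$ and
$Z$ is isomorphic to $X$. The space $L_p(0,1)$ is primary by work of Enflo and
Maurey \cite{Ma}; see also Alspach, Enflo and Odell \cite{AEO}. The Schatten
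class $S_p$, $1<p<\infty$, is primary by a theorem of Arazy \cite{A}, and so is
$B(\ell_2)$ by a theorem of Blower \cite{Bl}. In view of \cite{CS}, the last
result covers all infinite dimensional hyperfinite factors with separable
predual. This leads to the problem whether the $L_p$-space of a factor, and in
particular of a hyperfinite factor, is primary for $1<p<\infty$, $p\ne2$. To our
knowledge it has not been decided for any factor which is not of type I. The
purpose of this paper is to show that the answer depends on the type.

\smallskip

The negative answer is given by an explicit decomposition. Let $\N$ be a
$\si$-finite factor of type III$_\la$, $0<\la<1$, equipped with a periodic
state. The modular group yields a Fourier expansion $x\sim\sum_{k\in\zz}x_k$ in
$L_p(\N)$. Put
\[\Delta_0x=x_0,\qquad \Delta_jx=\sum_{2^{j-1}\le|k|<2^j}x_k\quad(j\ge1).\]
Littlewood--Paley theory gives
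\[L_p(\N)=\Big(\sum_{j\ {\rm even}}\Delta_j\Big)L_p(\N)\ \oplus\
 \Big(\sum_{j\ {\rm odd}}\Delta_j\Big)L_p(\N).\]
We show in section \ref{III} that neither summand contains a complemented
subspace isomorphic to $L_p(\N)$. By a theorem of Haagerup, Rosenthal and
Sukochev \cite{HRS}, the hyperfinite III$_1$ factor is then covered too. On the
other hand, we prove in section \ref{II} that $L_p(\R)$ is primary, where $\R$
is the hyperfinite II$_1$ factor. The difference is visible in the algebra of
bounded operators. Like $B(L_p(0,1))$ (see \cite{DJS}), the algebra
$B(L_p(\R))$ has one maximal ideal, while $B(L_p(\N))$ has at least
$2^{2^{\aleph_0}}$.

\smallskip

The method comes from the work of Junge and Xu \cite{JX2} on the noncommutative
Rosenthal inequality. They show that the norm of an independent array is
determined by its diagonal term and its conditioned row and column square
functions, and they use this to analyze arbitrary isomorphic copies of matrix
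spaces in $L_p$. We apply this principle to arrays which are far from square.
Indeed, the elements of frequency $k$ in $L_p(\N)$ contain natural arrays with
about $\la^{-k}$ times as many rows as columns. Their rectangular subarrays give
upper bounds for the square functions of any isomorphic image. If the image is
complemented, the same inequality also attaches a density to each row and to
each column (section \ref{arrays}). The position of these densities relative to
the state forces the frequency of the image to be close to $\pm k$ (section
\ref{spectrum}).

\smallskip

The closest earlier results compare the $L_p$-spaces of different algebras.
Haagerup and Musat \cite{HM} recovered modular information from preduals in the
completely bounded category, by means of Grothendieck type factorization.
Recently Gao, Huang and Zhu \cite{GHZ} showed that hyperfinite type III algebras
give a continuum of $L_p$-spaces which are not isomorphic even as Banach spaces.
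Here we compare spectral subspaces of a single $L_p$-space. No complete
boundedness is assumed, so an embedding may mix rows and columns. Proposition
\ref{two sides} deals with this difficulty.

\smallskip

We now fix notation. All $L_p$-spaces are Haagerup's; see \cite{PX2}. Let $\M$
be a von Neumann algebra with a normal faithful state $\f$. Normal functionals
are identified with their densities in $L_1(\M)$, and the density of $\f$ is
also written $D$. The centralizer $\M_\f$ consists of the elements commuting
with $D$, and $\f$ is a trace on it. The modular group $\si_\tau$ extends to a
strongly continuous group of isometries of $L_p(\M)$, $p<\infty$.

Fix $0<\la<1$. We call $\f$ \emph{periodic} if $\si_{2\pi/\log\la}={\rm id}$.
In this case $y\in L_p(\M)$ has \emph{degree} $k\in\zz$ if
$\si_\tau(y)=\la^{ik\tau}y$ for all $\tau$. Then
\[D^ay=\la^{ka}yD^a,\qquad a\ge0.\]
For $A\subset\zz$ let $L_p^A(\M)$ be the closed span of the elements with degree
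in $A$, and let $P_A$ be the corresponding spectral projection. For
$1<p<\infty$ the space $L_p(\M)$ is UMD \cite{PX2}. Bourgain's vector-valued
multiplier theorem \cite{Bo}, applied to the periodic function
$\tau\mapsto\si_\tau(y)$, shows that the $P_A$ are uniformly bounded when $A$
runs over the finite or infinite intervals. It also shows that
$\sum_{j\in S}\Delta_j$ is a bounded projection for every set $S$. These
projections commute with left and right multiplication by $\M_\f$.

A $\si$-finite factor $\N$ of type III$_\la$ has a periodic state $\om$ whose
centralizer is a II$_1$ factor, and it contains an isometry $v$ of degree $1$
(see \cite{C,T}). We always equip $\N$ with such a state.

Let $2\le p<\infty$, let $(y_i)$ be a finite sequence in $L_p(\M)$ and let
$(\e_i)$ be independent signs. The variables $\e_i\ten y_i$ are independent over
$\M$. In the Rosenthal inequality \cite[Theorem 2.1]{JX2} for these variables
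the diagonal term is dominated by the square functions. Thus
\begin{equation}\label{ros}
 \frac12\Big\|\sum_i y_i^*y_i+y_iy_i^*\Big\|_{p/2}\le
 \ez\Big\|\sum_i\e_iy_i\Big\|_p^2\le
 C_p\Big\|\sum_i y_i^*y_i+y_iy_i^*\Big\|_{p/2}.
\end{equation}
This case of the inequality goes back to Lust-Piquard \cite{LP}.


\section{Row and column densities}\label{densities}

This section collects three lemmas on Hilbertian seminorms on $L_p(\M)$. In
sections \ref{densities}--\ref{spectrum} the state $\f$ is periodic and
\[2<p<\infty,\qquad s=\frac12-\frac1p,\qquad q=\frac p2,\qquad q'=\frac1{2s}.\]
Let $\Sigma$ be the positive part of the unit ball of $L_1(\M)$. For
$\psi\in L_1(\M)_+$ and $y\in L_p(\M)$ put
\[r_\psi(y)=\|\psi^sy\|_2,\qquad c_\psi(y)=\|y\psi^s\|_2,\qquad
 \rho_\psi=r_\psi+c_\psi.\]
Thus $r_\psi(y)^2=\tr(\psi^{2s}yy^*)$ and $c_\psi(y)^2=\tr(\psi^{2s}y^*y)$. The
index is omitted when $\psi=\f$.

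Right multiplication by a contraction of $\M$ does not increase $r_\psi$, and
left multiplication does not increase $c_\psi$. Elements of different degrees
are orthogonal for $r$ and for $c$. Hence neither $r$ nor $c$ is increased by
the $P_A$, or by multiplication on either side by contractions of $\M_\f$.
Moreover,
\begin{equation}\label{degree}
 r(y)\le\la^{sk}c(y)\ \text{ on }L_p^{[k,\infty)}(\M),\qquad
 c(y)\le\la^{-sk}r(y)\ \text{ on }L_p^{(-\infty,k]}(\M).
\end{equation}
Taking adjoints exchanges $r$ and $c$, exchanges left and right, and reverses
degrees. So each estimate below has a mirror version.

\begin{lemma}\label{local}
Let $\psi\in L_1(\M)_+$, $y\in L_p(\M)$, and let $e\in\M$ be a projection.
\begin{enumerate}[\rm(i)]
\item $\|e\psi^{2s}e\|_{q'}\le\psi(e)^{2s}$ and
 $r_\psi(ey)\le\psi(e)^s\|y\|_p$.
\item If $e\in\M_\f$ and $\psi\le\theta\f$ on the positive part of $e\M_\f e$,
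 then $r_\psi(ey)\le C_{p,\la}\,\theta^s\,r(ey)$.
\end{enumerate}
\end{lemma}

\pf Since $0<2s<1$, Hansen's inequality \cite{H} gives
$e\psi^{2s}e\le(e\psi e)^{2s}$; it passes to measurable operators by truncation.
This and the H\"older inequality imply (i).

For (ii), the same inequality allows us to replace $\psi$ by $e\psi e$. By
homogeneity we may thus assume $\psi\le\f$ on $(\M_\f)_+$, and we have to prove
$r_\psi\le C_{p,\la}r$. It suffices to consider $y=xD^{1/p}$, where
$x=\sum x_k$ is a finite sum and $x_k\in\M$ has degree $k$. Let $\nabla$ be the
relative modular operator of $(\psi,\f)$ on $L_2(\M)$. It is positive and
self-adjoint, and $\nabla^a(xD^{1/2})=\psi^axD^{1/2-a}$ for $0<a\le1/2$. Put
$\zeta_k=x_kD^{1/2}$ and $\zeta=\sum\zeta_k$. As $x_kx_k^*\in\M_\f$,
\[\|\nabla^{1/2}\zeta_k\|_2^2=\psi(x_kx_k^*)\le\f(x_kx_k^*)
 =\la^k\|\zeta_k\|_2^2.\]
If $Q_j$ is the spectral projection of $\nabla$ for $(\la^{j+1},\la^j]$, it
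follows that
\[\|Q_j\nabla^s\zeta\|_2\le\sum_k a_{k-j}\,\la^{sk}\|\zeta_k\|_2,\qquad
 a_i=\la^{-si}\min\big(1,\la^{(i-1)/2}\big).\]
The sequence $(a_i)_{i\in\zz}$ is summable because $0<s<1/2$. Young's inequality
yields
\[r_\psi(y)^2=\|\nabla^s\zeta\|_2^2\le C_{p,\la}^2\sum_k\la^{2sk}\|\zeta_k\|_2^2
 =C_{p,\la}^2\,r(y)^2.\]
\qd

The next lemma is the little Grothendieck theorem for $L_p$; compare \cite{LPX}.

\begin{lemma}\label{GT}
For every bounded operator $T$ from $L_p(\M)$ into a Hilbert space there is
$\psi\in\Sigma$ such that $\|Ty\|\le C_p^{1/2}\|T\|\,\rho_\psi(y)$ for all $y$.
\end{lemma}

\pf By \eqref{ros}, for each finite sequence $(y_i)$ there is $F$ in the
positive part of the unit ball of $L_{q'}(\M)$ with
\[\sum_i\|Ty_i\|^2\le C_p\|T\|^2\sum_i\tr\big(F(y_i^*y_i+y_iy_i^*)\big).\]
The set of such positive $F$ is convex and weakly compact. By the minimax
theorem one $F$ works for all sequences. Take $\psi=F^{q'}$. \qd

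We also need a quantitative splitting of Kadec--Pe\l czy\'nski type; see
\cite{RX} for related results on sequences.

\begin{lemma}\label{split}
For every $\eta>0$ there is $\theta>0$ with the following property. Given
$\psi,\chi\in\Sigma$, there are a projection $b\in\M$ and $Z\in L_{q'}(\M)_+$
such that
\[\psi(b)\le\eta,\qquad\|Z\|_{q'}\le\eta,\qquad
 (1-b)\chi^{2s}(1-b)\le\theta\psi^{2s}+Z.\]
\end{lemma}

\pf Let $m$ be a large integer, $F=\chi^{2s}$ and $G=\psi^{2s}$. Let $X_j$ be
the positive part of $F-m^jG$ and $b_j$ its support. From
$X_j+m^jb_jGb_j=b_jFb_j$ we get
\[\|X_j\|_{q'}\le1,\qquad\|b_jGb_j\|_{q'}\le m^{-j}.\]
Also $b_{j+1}X_jb_{j+1}\ge b_{j+1}(F-m^jG)b_{j+1}\ge X_{j+1}$. Since pinching is
contractive,
\[\|(1-b_{j+1})X_j(1-b_{j+1})\|_{q'}^{q'}\le\|X_j\|_{q'}^{q'}-\|X_{j+1}\|_{q'}^{q'}.\]
Choose $1\le j\le m$ for which the right hand side is at most $1/m$, and let
$b=b_{j+1}$. We have $F\le m^jG+X_j$ and $(1-b)G(1-b)\le2G+2bGb$. Hence
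\[(1-b)F(1-b)\le2m^mG+Z,\qquad Z=2m^jbGb+(1-b)X_j(1-b),\]
and $\|Z\|_{q'}\le2/m+m^{-1/q'}$. Finally, by the H\"older inequality,
$\psi(b)\le\|b\psi^s\|_{1/s}=\|bGb\|_{q'}^{1/2}\le1/m$. It remains to take $m$
large enough and $\theta=2m^m$. \qd


\section{Rectangular arrays}\label{arrays}

In this section and the next one $\N$ is a $\si$-finite factor of type
III$_\la$, and $B$ is a nonempty set of positive integers. We are given bounded
operators
\begin{equation}\label{UV}
 U:L_p^B(\N)\to L_p(\M),\qquad V:L_p(\M)\to L_p(\N),\qquad
 VUx=x\quad\big(x\in L_p^B(\N)\big).
\end{equation}
The symbol $\lesssim$ denotes an inequality up to a constant depending only on
$p,\la,\|U\|$ and $\|V\|$.

Let $\ga$ run over the finite words in the letters $0,1$, and put
$\mu_\ga=2^{-|\ga|}$. We write $\ga\preceq\al$ if $\ga$ is an initial segment of
$\al$. Fix projections $p_\ga\in\N_\om$ with
\[p_\emptyset=1,\qquad p_\ga=p_{\ga0}+p_{\ga1},\qquad\om(p_\ga)=\mu_\ga.\]
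Given $k\in B$, define the integer $t\ge0$ by $\la^k\le2^{-t}<2\la^k$. For
$n\ge0$ the \emph{rows} of our array are the words $\al$ of length $n+t$, and
its \emph{columns} are the words $\be$ of length $n$. Thus
\begin{equation}\label{ratio}
 \la^k\mu_\be\le\mu_\al<2\la^k\mu_\be.
\end{equation}
The range projection of $v^kp_\be$ belongs to the factor $\N_\om$ and has trace
$\la^k\mu_\be$. So there is a partial isometry $u_{\al\be}$ of degree $k$ with
$u_{\al\be}^*u_{\al\be}=p_\be$ and $u_{\al\be}u_{\al\be}^*\le p_\al$. Set
\[x_{\al\be}=\mu_\be^{-1/p}u_{\al\be}\,\om^{1/p},\qquad
 h_{\al\be}=Ux_{\al\be},\qquad
 \xi_{\al\be}(y)=\mu_\be^{-1/p'}\tr\big(\om^{1/p'}u_{\al\be}^*Vy\big).\]
Then $\|x_{\al\be}\|_p=1$ and $\xi_{\al\be}(h_{\al\be})=1$.

From now on, until the end of section \ref{spectrum}, $\ez$ denotes the average
over all $(\al,\be)$. We often omit these indices. For an array
$y=(y_{\al\be})$ in $L_p(\M)$ let
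\[\Pi(y)=\ez\,|\xi_{\al\be}(y_{\al\be})|.\]
This is a seminorm and $\Pi(h)=1$.

\begin{lemma}\label{primal}
Let $W$ be an operator on $L_p(\M)$ and $y=Wh$. If $I$ is a set of rows and $J$
a set of columns, then
\[\Big\|\frac1{|I||J|}\sum_{(\al,\be)\in I\times J}y_{\al\be}^*y_{\al\be}
 +y_{\al\be}y_{\al\be}^*\Big\|_q\lesssim\|W\|^2\min(|I|,|J|)^{-2s}.\]
In particular, $\ez\,\rho(h)^2\lesssim2^{-2sn}$.
\end{lemma}

\pf By \eqref{ratio},
\[x_{\al\be}^*x_{\al\be}=\mu_\be^{-2/p}p_\be\,\om^{2/p},\qquad
 x_{\al\be}x_{\al\be}^*\le(2/\mu_\al)^{2/p}p_\al\,\om^{2/p}.\]
The sums of these elements over $I\times J$ have $L_q$-norms $|I||J|^{2/p}$ and
at most $2|J||I|^{2/p}$, respectively. Apply the right half of \eqref{ros} to
the $x_{\al\be}$, then the operator $WU$, and then the left half of \eqref{ros}
to the $y_{\al\be}$. \qd

\begin{lemma}\label{dual}
There are $\psi_\ga\in\Sigma$, independent of $k$ and $n$, such that for all
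$y\in L_p(\M)$
\[|\xi_{\al\be}(y)|\lesssim(\mu_\ga/\mu_\al)^s\rho_{\psi_\ga}(y)\ \text{ if }
 \ga\preceq\al,\qquad
 |\xi_{\al\be}(y)|\lesssim(\mu_\ga/\mu_\be)^s\rho_{\psi_\ga}(y)\ \text{ if }
 \ga\preceq\be.\]
\end{lemma}

\pf Let $\om_\ga=p_\ga\om/\mu_\ga$, which is a state. Define $\psi_\ga$ by
applying Lemma \ref{GT} to
\[y\mapsto\big(\om_\ga^s(Vy),\,(Vy)\om_\ga^s\big)\in L_2(\N)\oplus_2L_2(\N).\]
Write $u=u_{\al\be}$. We have $1/p'=1/2+s$ and
$\|\om^{1/2}u^*\|_2=\mu_\be^{1/2}$. If $\ga\preceq\be$, then
\[|\xi_{\al\be}(y)|=\mu_\be^{-1/p'}\big|\tr\big(\om^{1/2}u^*(Vy)p_\ga\om^s\big)\big|
 \le(\mu_\ga/\mu_\be)^s\|(Vy)\om_\ga^s\|_2.\]
If $\ga\preceq\al$, we use $\om^su^*=\la^{-sk}u^*p_\ga\om^s$ and get
\[|\xi_{\al\be}(y)|\le(\la^k\mu_\be)^{-s}\mu_\ga^s\,\|\om_\ga^s(Vy)\|_2.\]
Now use \eqref{ratio}. \qd

The following result says that one side of the array cannot account for both the
rows and the columns. Its point is the uniformity in $n$.

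\begin{prop}\label{two sides}
Let $k\in B$ and $0<\e<1$. There are $\ell\in\nz$ and $K<\infty$ such that for
all $n\ge\ell$ and all contractions $W$ on $L_p(\M)$
\[\Pi(Wh)\lesssim\e+K2^{sn}\min\Big\{\big(\ez\,r(Wh)^2\big)^{1/2},\
 \big(\ez\,c(Wh)^2\big)^{1/2}\Big\}.\]
\end{prop}

\pf Take $\theta$ from Lemma \ref{split} for $\eta=\e^{1/s}\le\e^2$, and choose
$\ell$ with $\theta2^{-2s\ell}\le\e^2$. Let $y=Wh$ and $m=2^{n-\ell}$. To
$(\al,\be)$ associate the initial segments $\ga\preceq\al$ and
$\nu\preceq\be$ of lengths $\ell+t$ and $\ell$. This divides the array into
$m\times m$ blocks indexed by $(\ga,\nu)$. By Lemma \ref{primal}, for every
$F\in L_{q'}(\M)_+$,
\begin{equation}\label{block}
 \text{the average of }\ \tr\big(F(y^*y+yy^*)\big)\ \text{ over a block is }
 \lesssim m^{-2s}\|F\|_{q'}.
\end{equation}

Let $\psi$ be the average of the $\psi_\ga$ over $|\ga|=\ell+t$. Apply Lemma
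\ref{split} to $\psi$ and $\psi_\nu$ to obtain $b_\nu$ and $Z_\nu$. By Lemma
\ref{dual},
\begin{align*}
 |\xi(y)|&\lesssim m^s\big[\rho_{\psi_\ga}(yb_\nu)
 +\rho_{\psi_\nu}(y(1-b_\nu))\big]\\
 &\le m^s\big[c_{\psi_\ga}(yb_\nu)+c_{\psi_\nu}(y(1-b_\nu))
 +r_{\psi_\ga}(y)+r_{\psi_\nu}(y)\big].
\end{align*}
For the first term, \eqref{block}, Lemma \ref{local} (i) and concavity give
\[\ez\,c_{\psi_\ga}(yb_\nu)^2\lesssim m^{-2s}\,\ez\,\psi_\ga(b_\nu)^{2s}
 \le m^{-2s}\,\ez\,\psi(b_\nu)^{2s}\le m^{-2s}\e^2.\]
For the second term we have
$c_{\psi_\nu}(y(1-b_\nu))^2\le\theta\,c_\psi(y)^2+\tr(Z_\nu y^*y)$. Use Lemma
\ref{primal} on the whole array for the first summand, and \eqref{block} for the
second. Then
\[\ez\,c_{\psi_\nu}(y(1-b_\nu))^2\lesssim\theta2^{-2sn}+\eta m^{-2s}
 \le2m^{-2s}\e^2.\]

The last two terms involve finitely many densities, none of which depends on $n$
or $W$. Since $\M D^s$ is dense in $L_{1/s}(\M)$, there is $K$ such that each
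$\psi_\ga^s$ and each $\psi_\nu^s$ has the form $aD^s+z$ with $\|a\|\le K$ and
$\|z\|_{1/s}\le\e$. By \eqref{block} applied to $z^*z$,
\[\ez\big(r_{\psi_\ga}(y)^2+r_{\psi_\nu}(y)^2\big)\lesssim
 K^2\,\ez\,r(y)^2+m^{-2s}\e^2.\]
As $m\le2^n$, this proves the estimate involving $r$. For the one involving $c$,
split $y$ as $b_\nu y+(1-b_\nu)y$ and use the mirror argument. \qd


\section{Stability of the modular spectrum}\label{spectrum}

We can now prove the main result.

\begin{theorem}\label{main}
Let $2<p<\infty$. Let $\N$ be a $\si$-finite factor of type {\rm III}$_\la$,
$0<\la<1$, and let $\M$ be a von Neumann algebra with a periodic state. Suppose
that $U$ and $V$ satisfy \eqref{UV} and that $U$ takes its values in
$L_p^A(\M)$, where $\emptyset\ne A\subset\zz$. Then
\[\sup_{k\in B}\ {\rm dist}\big(k,\,A\cup(-A)\big)<\infty.\]
\end{theorem}

\pf Assume that the supremum is infinite, and fix $0<\e<1$. The restriction of
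$\psi_\ga$ to the finite algebra $\M_\f$ has the form $\f(w_\ga\,\cdot)$, where
$w_\ga\ge0$ is affiliated with $\M_\f$ and $\f(w_\ga)\le1$. Let
$e_\ga(\Omega)\in\M_\f$ be the spectral projection of $\mu_\ga w_\ga$ for a set
$\Omega$. By Chebyshev's inequality,
\begin{equation}\label{cheb}
 \f\big(e_\ga([\theta,\infty))\big)\le\mu_\ga/\theta,\qquad\theta>0.
\end{equation}
For $0<L<H$ put
\[\delta_\ga(L,H)=\psi_\ga\Big(e_\ga\big([2^{-H},2^{-L})\cup(2^L,2^H]\big)\Big).\]

\smallskip

\noindent{\it Claim.} For every $L>0$ there are $H>L$ and integers $t,\ell$ such
that for all $n\ge\ell$
\begin{equation}\label{claim}
 1\lesssim\e+\big(\ez\,\delta_\al(L,H)\big)^s+\big(\ez\,\delta_\be(L,H)\big)^s,
\end{equation}
where $\al$ runs over the words of length $n+t$ and $\be$ over those of length
$n$.

\smallskip

Let us first deduce a contradiction from the claim. Apply it $J$ times, with
$L_1=1$ and $L_{j+1}=H_j$, and let $t_j,\ell_j$ be the resulting integers. Let
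$d_j(n)$ be the average of $\delta_\ga(L_j,H_j)$ over the words of length $n$.
The spectral sets for different $j$ are disjoint, so $\sum_jd_j(n)\le1$ for
every $n$. If $N\ge\max_j\max(t_j,\ell_j)$, it follows that
\[\sum_{j=1}^J\ \sum_{N\le n<2N}\big(d_j(n)+d_j(n+t_j)\big)\le3N.\]
Hence $d_j(n)+d_j(n+t_j)\le3/J$ for some $j$ and some $n\ge\ell_j$. Then
\eqref{claim} gives $1\lesssim\e+J^{-s}$. This is false for small $\e$ and large
$J$.

\smallskip

We turn to the claim. Choose $d$ with $2^{2sL}\la^{sd}\le\e$. By assumption
there is $k\in B$ such that
\begin{equation}\label{gap}
 k\ge d,\qquad A\cap[k-d,k+d]=A\cap[-k-d,-k+d]=\emptyset.
\end{equation}
We use the arrays of section \ref{arrays} for this $k$. Let $\ell$ and $K$ be
given by Proposition \ref{two sides}, and let $n\ge\ell$. We shall cut $h$ into
a bounded number of pieces and estimate $\Pi$ on each of them.

\smallskip

\noindent{\it Step 1: two truncations independent of the entry.}
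Choose $G$ and $\theta$ so that $K\la^{sG}\le\e$ and $K\theta^{-s}\le\e$. Put
\[h'=P_{[-G,G]}h,\qquad f=e_\emptyset((\theta,\infty)).\]
Then $\|h'_{\al\be}\|_p\lesssim1$ and $\f(f)\le1/\theta$. By \eqref{degree} and
Lemmas \ref{primal} and \ref{local} (i),
\[\ez\,r(P_{(G,\infty)}h)^2\lesssim\la^{2sG}2^{-2sn},\qquad
 \ez\,r(fh')^2\lesssim\theta^{-2s}2^{-2sn}.\]
The same bounds hold for $\ez\,c(P_{(-\infty,-G)}h)^2$ and
$\ez\,c((1-f)h'f)^2$, respectively. Each of these four arrays is the image of
$h$ under a single operator of norm $\lesssim1$. Proposition \ref{two sides}
therefore yields
\begin{equation}\label{step1}
 \Pi\big(h-(1-f)h'(1-f)\big)\lesssim\e.
\end{equation}

\noindent{\it Step 2: removing the large values of the densities.}
Choose $H>L$, independently of $n$, such that
\[\theta^s\la^{-sG}2^{-sH}\le\e,\qquad2^{s(t-H)}\le\e.\]
For each entry $(\al,\be)$ define projections in $\M_\f$ by
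\[e=f\vee e_\al((2^H,\infty))\vee e_\be((2^H,\infty)),\qquad b=e-f.\]
Since $\f$ is a trace on $\M_\f$, \eqref{cheb} gives
$\f(b)\le2^{1-H}\mu_\be$. We have
\[(1-f)h'(1-f)=bh'(1-f)+(1-e)h'b+(1-e)h'(1-e).\]
Let $y$ be one of the first two terms. By Lemma \ref{local} (i), one of $r(y)$
and $c(y)$ is $\lesssim\f(b)^s$. Since $y\in L_p^{[-G,G]}(\M)$, \eqref{degree}
implies $\rho(y)\lesssim\la^{-sG}\f(b)^s$. Moreover $y=(1-f)y(1-f)$. So Lemma
\ref{dual} with $\ga=\emptyset$ and Lemma \ref{local} (ii) give
\begin{equation}\label{step2}
 |\xi(y)|\lesssim\mu_\be^{-s}\theta^s\rho(y)\lesssim
 \theta^s\la^{-sG}2^{-sH}\le\e.
\end{equation}

\noindent{\it Step 3: the remaining corner.}
Write $\delta_\ga=\delta_\ga(L,H)$ and $e_\ga^0=e_\ga([2^{-L},2^L])$. Let
$y=(1-e)y(1-e)$ and $\ga\in\{\al,\be\}$. The projection $e_\ga((2^H,\infty))$
annihilates $y$ on both sides. Its complement is the sum of
$e_\ga([0,2^{-H}))$, of $e_\ga^0$, and of the projection defining $\delta_\ga$.
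Apply Lemma \ref{local} (ii) to the first two and Lemma \ref{local} (i) to the
third. Together with Lemma \ref{dual}, this gives
\begin{align}
 |\xi(y)|&\lesssim\mu_\al^{-s}\Big[2^{-sH}\rho(y)
 +2^{sL}\big(r(e_\al^0y)+c(ye_\al^0)\big)\Big]+\delta_\al^s\|y\|_p,
 \label{row}\\
 |\xi(y)|&\lesssim\mu_\be^{-s}\,2^{sL}\rho(y)+\delta_\be^s\|y\|_p.\label{col}
\end{align}
All the elements $y$ considered below satisfy $\|y\|_p\lesssim1$,
$r(y)\le r(h)$ and $c(y)\le c(h)$. By Lemma \ref{primal}, the first term in
\eqref{row} thus has average $\lesssim2^{s(t-H)}\le\e$.

Let $a=(e\vee e_\al^0)-e$ and $a'=1-e-a$. Then $\f(a)\le2^L\mu_\al$ by
\eqref{cheb}, and $e_\al^0a'=0$. We decompose
\[(1-e)h'(1-e)=a'h'a'+ah'a+ah'a'+a'h'a.\]

For $y=a'h'a'$ we have $e_\al^0y=ye_\al^0=0$. So \eqref{row} gives
$\Pi(y)\lesssim\e+\ez\,\delta_\al^s$.

For $y=ah'a$ we have $\rho(y)\lesssim\f(a)^s$. By \eqref{col}, \eqref{ratio} and
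$k\ge d$,
\[\Pi(y)\lesssim2^{2sL}\la^{sk}+\ez\,\delta_\be^s\le\e+\ez\,\delta_\be^s.\]

For $y=ah'a'$ we use the gap \eqref{gap}. It allows us to write $y=y_-+y_+$ with
\[y_-=a\big(P_{(-\infty,k-d)}h'\big)a',\qquad
 y_+=a\big(P_{(k+d,\infty)}h'\big)a'.\]
Now $r(y_-)\lesssim\f(a)^s$, so
$\rho(y_-)\lesssim\la^{-s(k-d)}2^{sL}\mu_\al^s$ by \eqref{degree}. Hence
\eqref{col} and \eqref{ratio} yield
\[\Pi(y_-)\lesssim2^{2sL}\la^{sd}+\ez\,\delta_\be^s\le\e+\ez\,\delta_\be^s.\]
On the other hand, $y_+e_\al^0=0$, and $r(e_\al^0y_+)\le\la^{s(k+d)}c(h)$ by
\eqref{degree}. Since $\ez\,c(h)\lesssim\mu_\be^s$, \eqref{row} and
\eqref{ratio} yield
\[\Pi(y_+)\lesssim\e+2^{sL}\la^{sd}+\ez\,\delta_\al^s\lesssim
 \e+\ez\,\delta_\al^s.\]

The last piece $a'h'a$ is the mirror image of $ah'a'$. It is estimated in the
same way, using the gap around $-k$.

We add these bounds to \eqref{step1} and \eqref{step2}. Since $\Pi(h)=1$ and
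$\ez\,\delta^s\le(\ez\,\delta)^s$, we obtain \eqref{claim}. \qd

\begin{rem}{\rm
Both ambiguities in Theorem \ref{main} are necessary. Left multiplication by $v$
shifts degrees by one and has a contractive left inverse. The canonical isometry
from $L_p(\N)$ onto $L_p(\N^{\rm op})$ reverses degrees.}
\end{rem}


\section{Factors of type III}\label{III}

In this section we apply Theorem \ref{main} to the Littlewood--Paley
decomposition. Let $1<p<\infty$, $p\ne2$, and let $\N$ be a $\si$-finite factor
of type III$_\la$, $0<\la<1$. For $S\subset\{0,1,2,\dots\}$ put
\[Q_S=\sum_{j\in S}\Delta_j,\qquad X_S=Q_SL_p(\N).\]

\begin{theorem}\label{LP}
If $X_S$ is isomorphic to a complemented subspace of a finite power
$(X_{S'})^m$, then $S\setminus S'$ is finite.
\end{theorem}

\pf The dyadic blocks are symmetric. So the adjoint of $Q_S$ for the trace
duality is $Q_S$ on $L_{p'}(\N)$, and we may assume $p>2$. We may also assume
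that $S$ is infinite, and then $S'\ne\emptyset$. Let $\M=\ell_\infty^m\ten\N$,
equipped with the product of the uniform state and $\om$. Up to isomorphism,
$(X_{S'})^m=L_p^A(\M)$, where $A=-A$ is the union of the blocks indexed by $S'$.
This space is complemented in $L_p(\M)$. The hypothesis thus provides operators
$U,V$ as in Theorem \ref{main}, with
\[B=\{3\cdot2^{j-2}:\ j\in S,\ j\ge2\}.\]
If $j\notin S'$, then ${\rm dist}(3\cdot2^{j-2},A)\ge2^{j-2}$. Therefore only
finitely many $j\in S$ lie outside $S'$. \qd

\begin{cor}\label{nonprimary}
Let $1<p<\infty$, $p\ne2$. Let $\N$ be a $\si$-finite factor of type
{\rm III}$_\la$, $0<\la<1$, or the hyperfinite factor of type {\rm III}$_1$.
\begin{enumerate}[\rm(i)]
\item $L_p(\N)$ is the direct sum of two closed subspaces, neither of which
 contains a complemented subspace isomorphic to $L_p(\N)$. In particular,
 $L_p(\N)$ is not primary.
\item $B(L_p(\N))$ has at least $2^{2^{\aleph_0}}$ maximal two-sided ideals.
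\end{enumerate}
\end{cor}

\pf By \cite{HRS}, the $L_p$-spaces of the hyperfinite III$_\la$ factors,
$0<\la\le1$, are all isomorphic. So we may assume $\la<1$. For (i) take the two
spaces $X_S$ given by the even and by the odd integers, and apply Theorem
\ref{LP}.

For (ii) let $\U$ be a free ultrafilter on $\{0,1,2,\dots\}$. Consider the ideal
generated by the $Q_S$ with $S\notin\U$. If it contained the identity, then the
identity would factor through $(X_S)^m$ for some $m$ and some $S\notin\U$. This
contradicts Theorem \ref{LP}, since the complement of $S$ is infinite. So this
ideal is contained in a maximal one. Distinct ultrafilters give distinct maximal
ideals, because no proper ideal contains both $Q_S$ and $1-Q_S$. There are
$2^{2^{\aleph_0}}$ free ultrafilters. \qd


\section{The hyperfinite II$_1$ factor}\label{II}

We finally show that the situation is reversed for $\R$. As in the commutative
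case \cite{Ma,AEO}, we compress a given operator until it is almost a scalar.
The compression is found by concentration on unitary groups \cite{GM}, and it is
controlled by martingale square functions.

\begin{theorem}\label{primary}
Let $1<p<\infty$. For every operator $T$ on $L_p(\R)$, the identity of $L_p(\R)$
factors through $T$ or through $1-T$. Consequently, $L_p(\R)$ is primary and
$B(L_p(\R))$ has a unique maximal ideal.
\end{theorem}

\pf Write $(\R,\tau)$ as the infinite tensor product of copies of $M_2$, and
realize $L_p(\R)$ by means of $\tau$. Let $\R_n$ be the product of the first $n$
factors, and $\E_n$ the conditional expectation onto it. A finite product of
copies of $M_2$ has an orthonormal basis of unitaries, formed by the tensor
products of $1$ and the Pauli matrices. We call it the Pauli basis.

For a sesquilinear form $\Psi$ on $\R_m$ and $n\le m$, define a form on $\R_n$
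by
\[(\Gamma_{n,m}\Psi)(a,b)=4^{n-m}\sum_w\Psi(a\ten w,b\ten w),\]
where $w$ runs over the Pauli basis of the factors $n+1,\dots,m$. Let
$\Phi(x,y)=\tau(y^*Tx)$. Fix a free ultrafilter $\U$ on $\nz$ and put
$\Phi_n=\lim_{m,\U}\Gamma_{n,m}\Phi$. Then
\[|\Phi_n(a,b)|\le\|T\|\,\|a\|_p\|b\|_{p'},\qquad\Gamma_{n,m}\Phi_m=\Phi_n.\]
The number $\kappa=\Phi_0(1,1)$ depends linearly on $T$ and equals $1$ for
$T=1$. Replacing $T$ by $1-T$ if necessary, we assume $|\kappa|\ge1/2$.

Let $0<\e<1$ and $\eta_k=64^{-k}\e$. We shall choose integers
$0=n_0<n_1<\cdots$ and unitaries $v_k,v_k'$ in the product of the factors
$n_{k-1}+1,\dots,n_k$. They define maps
\[\iota_k(z)=v_k(z\ten1)v_k'\quad(z\in M_2),\qquad
 J_k=\iota_1\ten\cdots\ten\iota_k:\R_k\to\R_{n_k},\]
and forms $\Psi_k=\Phi_{n_k}(J_k\,\cdot,J_k\,\cdot)$ on $\R_k$, with
$\Psi_0(1,1)=\kappa$. A form $\Psi$ on $\R_k$ extends to $\bigcup_m\R_m$ by
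\[\widetilde\Psi(a\ten z,b\ten z')=\Psi(a,b)\,\tau(z'^*z).\]
We require that, for all Pauli basis elements $x,y\in\R_k$, $y'\in\R_l$ with
$l<k$, and $z\in M_2$,
\begin{enumerate}[(a)]
\item $|\Psi_k(x,y)-\widetilde\Psi_{k-1}(x,y)|\le\eta_k$;
\item $|\Phi(J_kx,J_ky)-\widetilde\Psi_{k-1}(x,y)|\le\eta_k$;
\item $|\Phi(J_kx,J_ly')|+|\Phi(J_ly',J_kx)|\le\eta_k$;
\item $|\tau(\iota_k(z))|\le\eta_k$.
\end{enumerate}
To make the $k$-th choice, let $n_k=m$ and take $v_k,v_k'$ independent and Haar
distributed. By Schur orthogonality, $\Psi_k(x,y)$ has mean
$\widetilde\Psi_{k-1}(x,y)$, and the mean of $\Phi(J_kx,J_ky)$ tends to this
number as $m\to\infty$ along $\U$. The quantities inside the absolute values in
(c) and (d) have mean zero. All these functions of $(v_k,v_k')$ are bounded.
They are also H\"older continuous for the $L_2(\tau)$-distance, with exponent
$2/\max(p,p')$ and a constant independent of $m$. By \cite{GM} they concentrate
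at their means as $m\to\infty$. There are finitely many conditions, so a
suitable choice exists.

Let $x\in\bigcup_m\R_m$ with $\tau(x)=0$. Put $x_k=\E_kx-\E_{k-1}x$ and
$Jx=\sum_{k\ge1}J_kx_k$. We claim that
\begin{equation}\label{J}
 \|Jx\|_r\le C_r'\|x\|_r,\qquad1<r<\infty.
\end{equation}
There are two trace preserving embeddings $\pi,\pi':\R\to\R$, given on the
$k$-th factor by $z\mapsto v_k(z\ten1)v_k^*$ and
$z\mapsto v_k'^*(z\ten1)v_k'$. For all $k$ and $a\in\R_k$ they satisfy
\[(J_ka)(J_ka)^*=\pi(aa^*),\qquad(J_ka)^*(J_ka)=\pi'(a^*a).\]
Thus $(x_k)\mapsto(J_kx_k)$ preserves the norms of both square functions. The
Burkholder--Gundy inequalities of Pisier and Xu \cite{PX1} then show that the
Rademacher average of $\|\sum\e_kJ_kx_k\|_r$ is at most a constant times
$\|x\|_r$. Here we use \eqref{ros} for $r\ge2$. For $r<2$ we first split $x$
into a column and a row martingale, and use that each square function dominates
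the Rademacher average. By (d),
\[\|\E_{n_{k-1}}J_kx_k\|_r\le2\cdot4^k\eta_k\|x\|_r.\]
So, up to summable errors, the $J_kx_k$ are martingale differences. Their
unconditionality \cite{PX1} gives \eqref{J}.

If a form on $\R_k$ is bounded by $\eta_k$ on pairs of Pauli basis elements,
then its extension has norm at most $16^k\eta_k$ on $L_p\times L_{p'}$. Let
$x,y$ be as above, with $\|x\|_p,\|y\|_{p'}\le1$. By (b) and (c),
\[\Phi(Jx,Jy)=\sum_{k\ge1}\widetilde\Psi_{k-1}(x_k,y_k)+O(\e),\]
with an absolute implied constant. Put
$\Theta_j=\widetilde\Psi_j-\widetilde\Psi_{j-1}$. We have
$\Theta_j(x_k,y_l)=0$ for distinct $k,l>j$. Hence
\[\sum_{k\ge1}\widetilde\Psi_{k-1}(x_k,y_k)
 =\kappa\,\tau(y^*x)+\sum_{j\ge1}\Theta_j(x-\E_jx,\,y-\E_jy)
 =\kappa\,\tau(y^*x)+O(\e)\]
by (a). In view of \eqref{J} for $r=p$ and $r=p'$, the operator $J^*TJ$ is
bounded on the trace zero subspace of $L_p(\R)$, and it is invertible there if
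$\e$ is small. This subspace contains a complemented copy of $L_p(\R)$, through
$x\mapsto{\rm diag}(1,-1)\ten x$. The first assertion follows.

Write $X=L_p(\R)$. A sequence of orthogonal corners of $\R$ gives a complemented
copy of $\ell_p(X)$ in $X$, whence $X\simeq\ell_p(X)$. If $X=Y\oplus Z$, then by
the first assertion one of the summands contains a complemented copy of $X$.
Pe\l czy\'nski's decomposition method shows that this summand is isomorphic to
$X$. Finally, the first assertion implies that the operators through which the
identity does not factor are closed under addition. As in \cite{DJ}, they
therefore form the largest proper ideal. \qd

\begin{rem}{\rm
Our arguments do not cover $p=1$, since the Littlewood--Paley projections and
martingale transforms are then not uniformly bounded. Among hyperfinite factors
we leave open the types II$_\infty$ and III$_0$.}
\end{rem}


\end{document}
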